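\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\wt}{\mathrm{wt}}

\title{The BPS monodromy of toric Calabi-Yau threefolds\\ from D4-branes and Stokes multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The BPS invariants of the quiver of a toric Calabi-Yau threefold, in all chambers, are encoded in one series, the BPS monodromy. We show that, up to an explicit central factor, it solves a finite system of linear equations whose coefficients are sums over two-dimensional crystals. This system determines every cohomological BPS invariant except those of D0-branes, which are known. We then prove that the numerical limits of these crystal sums are the Stokes multipliers of the $q$-difference operator quantizing the mirror curve. This identifies the Donaldson-Thomas transformation of every toric Calabi-Yau threefold, with or without compact divisors: it is the unique map that turns $q$ into $q^{-1}$ and preserves the Stokes multipliers.
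\end{abstract}

\tableofcontents

\section{Introduction}

A consistent brane tiling describes a toric Calabi-Yau threefold $X$ by a quiver with potential $(Q,W)$. The cohomological Donaldson-Thomas (DT) invariants of its stacks of representations form a series $\A(x)$, the BPS monodromy. For any generic stability parameter $\theta$, the BPS invariants $\Omega_{\theta,d}$ are read off from the factorization \cite{KS,DM}
\begin{align}\label{HN}
\A(x)=\prod^{\curvearrowright}_{l}\Exp\Big(\sum_{d\in l}\frac{\Omega_{\theta,d}}{\LL^{1/2}-\LL^{-1/2}}x^d\Big),
\end{align}
where the rays $l$ are ordered by slope. Knowing $\A(x)$ therefore means knowing the BPS spectrum in every chamber. The numerical limit of conjugation by $\A(x)$ is called the DT transformation.

For quivers coming from local systems on surfaces, the DT transformation has a geometric description that does not mention BPS states. It is the spectrum generator of Gaiotto, Moore and Neitzke \cite{GMN1}, determined in higher rank by Goncharov and Shen \cite{GS}. For Grassmannians and double Bruhat cells it is a twist map \cite{Weng}. In these cases it is a finite composition of mutations. For toric threefolds one expects the $q$-difference equation of the mirror curve to take the place of the local system, and this has been explored for local del Pezzo surfaces \cite{DL}. To our knowledge no general statement has been proven.

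When $X$ has compact divisors, the explicit results concern particular geometries: a chamber with explicit spectrum for local $\mathbb{F}_0$ \cite{Lon}, or the attractor invariants of local toric del Pezzo surfaces \cite{BDLP,Xing}. For an arbitrary tiling, the localization formulas of Mozgovoy and Reineke \cite{MR} and of Descombes \cite{Des} give $\A(x)$ term by term from the three-dimensional crystals of a D6-brane framing. Descombes also computes the series of the two-dimensional crystals of a D4-brane framing \cite{NYY}, and notes that no simple formula is known relating it to $\A(x)$ \cite[Sec.~2.3.2]{Des}.

Our first result is such a relation, together with the fact that two-dimensional crystals determine the whole spectrum. Every arrow $a:i\to j$ defines two opposite wedges in the periodic tiling. Let $Z^+_a(x)$ and $Z^-_a(x)$ count the crystals in these wedges, weighted by explicit powers of $\LL^{1/2}$ that depend on a generic slope $\sigma$ (Definition \ref{defcrystal}). Put $S_a(x^d)=\LL^{(d_i-d_j)/2}x^d$ and $\delta=(1,\dots,1)$. Write $\A=E^\sigma\A^\sigma$, where $E^\sigma$ is the explicit central series \eqref{central}.

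\begin{theorem}(Theorem \ref{theoref})
For every consistent brane tiling and every arrow $a$,
\begin{align}
Z_a^+\;S_a^{-1}(\A^\sigma)=S_a(\A^\sigma)\;Z_a^-.
\end{align}
The equations for the arrows of a spanning tree of $Q$ determine $\A$ up to a series in $x^\delta$. Hence they determine $\Omega_{\theta,d}$ for all generic $\theta$ and all $d\notin\mathbb{N}\delta$.
\end{theorem}

The remaining invariants $\Omega_{n\delta}$ are given by \cite[Prop.~3.5]{Des}. In the numerical limit the system can be solved. Let $F_a^\pm(y)$ be the unweighted generating series of the crystals in the two wedges, and set
\begin{align}\label{defY}
Y_k^\pm(y)=y_k\prod_{s(a)=k}F_a^\pm(y)^{-1}\prod_{t(a)=k}F_a^\pm(y)^{-1},\qquad k\in Q_0.
\end{align}

\begin{theorem}(Theorem \ref{theonum})
The DT transformation is $T=(Y^-)^{-1}\circ Y^+$. The generating series $F_i$ of three-dimensional crystals satisfy $F_j(y)F_a^+(y)=F_i(y)F_a^-(T(y))$ for every arrow $a:i\to j$.
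\end{theorem}

For $\mathbb{C}^3/\mathbb{Z}_3$ this is a functional equation for coloured plane partitions in terms of coloured ordinary partitions, see \eqref{P2}.

Our main result explains this formula through the mirror curve. Let $\K(y)$ be the Kasteleyn operator of the periodic tiling with tile weights $y_k$. It is a $q$-difference operator with $q=y^\delta$, and it quantizes the mirror curve \cite{GK,Sem}. Each zig-zag path carries a formal solution of $\K(y)\psi=0$. At each crossing $a$ of two zig-zag paths, we show that one of the two formal solutions extends uniquely to a subdominant solution in the wedge. Comparing it with the other formal solution defines a Stokes multiplier $\mu_a^+$. When $q$ is large instead of small, the opposite wedge gives a multiplier $\mu_a^-$. We prove that these multipliers are the series $F_a^\pm$, up to normalization, and obtain:

\begin{theorem}(Theorem \ref{theoRH})
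For a geometrically consistent brane tiling, $y'=T(y)$ is the unique substitution $y'_k=y_k(1+O(y))$ such that $\K(y)$ and $\K(1/y')$ have the same Stokes multipliers, up to rescaling of the formal solutions.
\end{theorem}

Every toric diagram has a geometrically consistent tiling (see \cite[Ch.~8]{Bro}, after Gulotta and Stienstra), so this applies to every toric Calabi-Yau singularity. The maps $Y^\pm$ are thus Riemann-Hilbert maps of the mirror curve for small and large $q$, and the DT transformation is the transition between them.

Several of our tools come from earlier work. Comparing the cyclic and cocyclic chambers of a framed quiver is the wall-crossing of framed BPS states \cite{GMN2,CN}, and wall-crossing of D4-branes was used for local curves in \cite{NYY}. We compute both chambers with the localization theorem of \cite{Des}. The matchings of Lemma \ref{lemmatch} are a periodic version of those of Muller and Speyer \cite{MS}, which were related to projective modules in \cite{CKP}. Our path sums follow Postnikov \cite{Pos}.

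All statements are about formal series, and the mirror interpretation is proven for the numerical limit only. We define Stokes multipliers directly on the lattice, in the spirit of \cite{Bir,RSZ}, and do not compare our normalization with theirs. We do not address the conjecture of \cite{Des} on attractor invariants.

The plan is as follows:
\begin{itemize}
\item In section 2 we state the results that we use and define the crystals of an arrow.
\item In section 3 we prove the equations for $\A(x)$ and take their numerical limit.
\item In section 4 we construct the Stokes multipliers and identify the DT transformation.
\item In section 5 we work out the conifold and local $\mathbb{P}^2$.
\end{itemize}

\section{Basic notions on toric quivers and their crystals}

\subsection{Brane tilings}

Fix a consistent brane tiling, with quiver with potential $(Q,W)$. The arrows have positive R-charges, for which every term of $W$ has charge $2$. Let $\Gamma$ be the periodic bipartite graph in the plane, $L$ its lattice of translations, and $\tilde Q$ the dual periodic quiver. Nodes of $\tilde Q$ are called tiles, and the colour of a tile is its image in $Q_0$. Arrows of $\tilde Q$ are identified with edges of $\Gamma$, the black vertex being on the left of the arrow. For a finite set of tiles $\pi$, we write $\pi_k$ for its tiles of colour $k$, and $d_\pi=(|\pi_k|)_k$. Paths are composed from right to left.

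In the Jacobian algebra of $\tilde Q$, the cycles of the potential based at a given tile are all equal, and define a central element $\kappa$. By \cite[Prop.~4.8, Rem.~4.10]{MR}, from any tile to any other there is a minimal path, unique modulo the relations. Every path with these endpoints equals $\kappa^n$ times the minimal one, for a unique $n\geq0$. We call $n$ the \emph{excess} of the path. A nontrivial closed path has positive excess, because its R-charge is positive.

We use the following facts from \cite[Sec.~2.2]{Des}. A side $z$ of the toric diagram, of lattice length $K_z$, corresponds to $K_z$ parallel zig-zag paths. They cut the torus into strips with dimension vectors $\alpha^z_k$, $k\in\mathbb{Z}/K_z\mathbb{Z}$. The side also gives a central element $v^z$, a sum of cycles of class $l_z\in L$. Each corner of the toric diagram carries exactly one perfect matching. The symmetric difference of the matchings at the two ends of $z$ is the union of the zig-zag paths of $z$.

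\subsection{Generating series and localization}

Let $\chi(d,d')=\sum_kd_kd'_k-\sum_{e\in Q_1}d_{s(e)}d'_{t(e)}$ and $\langle d,d'\rangle=\chi(d,d')-\chi(d',d)$. Generating series live in the quantum affine space
\[
x^dx^{d'}=\LL^{\langle d,d'\rangle/2}x^{d+d'}.
\]
Their coefficients are classes of monodromic mixed Hodge structures, with the $\LL^n-1$ inverted. We write $[\,\cdot\,]^{vir}$ for the class of the normalized vanishing cycle cohomology with compact support, so that $\A=\sum_d[\mathfrak{M}_d]^{vir}x^d$. Put $\nu=\LL^{1/2}-\LL^{-1/2}$. For an integral linear form $g$ let $S_g(x^d)=\LL^{g(d)/2}x^d$, and write $S_i$ when $g(d)=d_i$.

A generic slope is an injective homomorphism $\sigma:L\to\mathbb{R}$. Let $\A^\sigma$ be the series of representations on which $v^z$ is nilpotent whenever $\sigma(l_z)<0$. On the critical locus, this means that all cycles of negative weight are nilpotent \cite[Lem.~4.1]{Des}. We will use four known results.

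\begin{itemize}
\item[(a)] \emph{Wall crossing} \cite[Thm.~B]{DM}. Consider a quiver with quasi-homogeneous potential, a Serre subcategory, and any stability condition. The series of the subcategory is the ordered product of the series of its semistable objects of each slope. In our conventions subobjects stand on the left.

\item[(b)] \emph{Localization} \cite[Sec.~4.3, 4.4]{Des}. Let $\mathbb{C}^*$ act on a smooth moduli space of framed representations, preserving the potential. The virtual class of the attracting locus is $\sum_F\LL^{\Ind_F/2}[F]^{vir}$. Here $F$ runs over the fixed components, and $\Ind_F$ is the number of positive tangent weights minus the number of negative ones.

\item[(c)] \emph{The central factor} \cite[Lem.~3.1, Prop.~3.7]{Des}. The $\alpha^z_k$ lie in the kernel of $\langle\cdot,\cdot\rangle$, and $\A=E^\sigma\A^\sigma$ with
\begin{align}\label{central}
E^\sigma=\Exp\Big((\LL+N-1)\sum_{n\geq1}x^{n\delta}+\sum_{\sigma(l_z)<0}\ \sum_{k\neq k'}\ \sum_{n\geq0}x^{n\delta+\alpha^z_k+\dots+\alpha^z_{k'-1}}\Big),
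\end{align}
where $N=\sum_{\sigma(l_z)<0}K_z$.

\item[(d)] \emph{D6-brane framing} \cite{MR}, \cite[Thm.~4.5]{Des}. The series $S_i(\A^\sigma)S_i^{-1}(\A^\sigma)^{-1}$ has coefficients in $\mathbb{Z}[\LL^{\pm1/2}]$. At $\LL^{1/2}=-1$, its coefficient of $x^d$ is $(-1)^{d_i+\chi(d,d)}$ times the number of pyramid partitions of dimension $d$ with top of colour $i$.
\end{itemize}

We denote by $F_i(y)=\sum_\pi y^{d_\pi}$ the unsigned generating series of these pyramid partitions, in commuting variables $y_k$.

\subsection{The two crystals of an arrow}

Let $a:i\to j$ be any arrow of $Q$, and choose a lift $a:u\to v$ to $\tilde Q$.

\begin{definition}\label{defcrystal}
Let $\Delta^+_a$ be the set of tiles $\tau$ such that no minimal path from $u$ to $\tau$ begins with $a$. Let $\Pi_a^+$ be the set of finite subsets of $\Delta_a^+$ which, together with any $\tau$, contain the tiles of all minimal paths from $u$ to $\tau$. Dually, $\Delta_a^-$ is the set of tiles $\tau$ such that no minimal path from $\tau$ to $v$ ends with $a$, and $\Pi_a^-$ is defined using minimal paths from $\tau$ to $v$. Elements of $\Pi_a^\pm$ are called crystals. We set
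\[
Z_a^\pm=\sum_{\pi\in\Pi_a^\pm}\LL^{\Ind(\pi)/2}x^{d_\pi},\qquad F_a^\pm=\sum_{\pi\in\Pi^\pm_a}y^{d_\pi},
\]
where, writing $e\tau$ for the target of the lift of $e$ with source $\tau$,
\begin{align}\label{index}
\Ind(\pi)=\sum_{e\in Q_1}\sum_{\substack{\tau\in\pi_{s(e)}\\ \tau'\in\pi_{t(e)}}}\sgn\sigma(e\tau-\tau')+\sum_{\tau\in\pi_i}\sgn\sigma(u-\tau)+\sum_{\tau\in\pi_j}\sgn\sigma(\tau-v).
\end{align}
\end{definition}

Each difference in \eqref{index} is between tiles of the same colour, so it lies in $L$. We call $a$ a \emph{corner arrow} if its two zig-zag paths belong to adjacent sides of the toric diagram. The D4-brane framings of \cite{NYY,Des} use such arrows, and for $\sigma$ positive on both sides their series $Z_D$ is our $Z_a^+$. We need the other arrows and the opposite wedges as well.

\section{Equations for the BPS monodromy}

\subsection{Torus fixed points}

Let $Q_a$ be obtained from $Q$ by adding a node $\infty$ and arrows $r:\infty\to i$ and $p:j\to\infty$, with potential $W_a=W+par$. A representation of dimension $(d,1)$ is \emph{cyclic} if it is generated by its component at $\infty$. It is \emph{cocyclic} if every nonzero subrepresentation contains that component. The corresponding moduli spaces $\mathcal{M}^+_d$ and $\mathcal{M}_d^-$, without relations, are smooth of dimension $d_i+d_j-\chi(d,d)$.

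Let $H$ be the torus rescaling the arrows of $Q$ and fixing each term of $W$. We let it fix $r$ and act on $p$ with the weight opposite to that of $a$, so that it preserves $W_a$. It acts on $\mathcal{M}_d^\pm$ through the torus with character lattice $L$.

\begin{lemma}\label{lemfix}
The critical points of $\mathrm{Tr}\,W_a$ on $(\mathcal{M}^\pm_d)^H$ are nondegenerate, and are in bijection with the crystals $\pi\in\Pi_a^\pm$ such that $d_\pi=d$. The index of the tangent space of $\mathcal{M}^\pm_d$ at $\pi$ is \eqref{index}, and
\begin{align}\label{parity}
\Ind(\pi)\equiv d_i+d_j+\chi(d,d)\pmod 2.
\end{align}
\end{lemma}

Proof: We treat the cyclic case. The other follows by dualizing representations.

A cyclic representation is a quotient of the module of paths starting at $\infty$, and it is fixed if and only if the quotient is graded by $H$-weights. The weight of a path of $Q$ starting at $i$ records the endpoint of its lift starting at $u$, and the component at $\infty$ has weight zero. So the fixed locus is a disjoint union of moduli spaces of cyclic representations of $\tilde Q$ with one framing $r:\infty\to u$, $p:v\to\infty$. The critical scheme on it parametrizes quotients of the projective module $P_\infty$ of the Jacobian algebra of this framed periodic quiver.

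The framing adds the relations $ar=0$ and $pa=0$. It alters only one of the old relations, adding $rp$ to $\partial_aW$. We claim that $\rho r=0$ for every path $\rho:u\to v$ of $\tilde Q$, and argue by induction on its R-charge.

The arrow $a$ has charge less than $2$, so it is minimal. Hence a sequence of old relations transforms $\rho$ into a path $\rho'a$. Each use of $\partial_aW$ produces an error $\pm\rho_2\,rp\,\rho_1r$, where $\rho_1:u\to v$ has smaller charge than $\rho$. These errors vanish by induction, so $\rho r=\rho'ar=0$.

It follows that $p$ acts by zero on $P_\infty$ and that all the old relations hold on it. Thus
\[
P_\infty=\mathbb{C}\oplus P_u/P_va,
\]
where $P_u$ and $P_v$ are the projective modules of the unframed algebra. A path from $u$ of positive excess can be made to begin with $a$. So $P_u/P_va$ has dimension one at the tiles of $\Delta_a^+$ and zero elsewhere. Its quotients with a given dimension vector in $\mathbb{N}^{\tilde Q_0}$ form a closed subscheme of a point. This subscheme is nonempty exactly when the dimension vector is the indicator function of a crystal. The critical scheme is therefore reduced and finite, which means that the critical points are nondegenerate.

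The tangent space at $\pi$ is the space of all arrows modulo the gauge Lie algebra, whose weights are symmetric. The matrix entry of $e$ from $\tau$ to $\tau'$ has weight $e\tau-\tau'$. The entries of $r$ and $p$ have weights $u-\tau$ and $\tau-v$. This gives \eqref{index}.

Finally choose a perfect matching of the tiling, and add $p$ to it if it does not contain $a$. Rescaling these arrows commutes with $H$, fixes $\pi$, and gives $W_a$ weight one. The nondegenerate Hessian pairs the weights $n$ and $1-n$. So the fixed component through $\pi$ has even dimension, and $\Ind(\pi)\equiv\dim\mathcal{M}_d^+$. $\Box$

\subsection{The cohomological equations}

Put $g_a(d)=d_i-d_j$ and $S_a=S_{g_a}$.

\begin{theorem}\label{theoref}
Let $\sigma$ be a generic slope.

$i)$ For every arrow $a$, the series $U=\A^\sigma$ satisfies
\begin{align}\label{main}
Z_a^+\,S_a^{-1}(U)=S_a(U)\,Z_a^-.
\end{align}

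$ii)$ If $\sigma(l_z)>0$ for the sides $z$ of both zig-zag paths through $a$, then $U=\A$ also satisfies \eqref{main}.

$iii)$ The series $U$ with constant term $1$ satisfying \eqref{main} for all arrows of a spanning tree of $Q$ are exactly the products $f(x^\delta)\A^\sigma$ with $f(0)=1$.
\end{theorem}

Proof: $i)$ It suffices to work up to an arbitrary bound on the dimension vectors. Choose $\mathbb{C}^*\to H$ whose restriction to $L$ is, up to a positive factor, close to $\sigma$. We can arrange that it has the same fixed loci as $H$, and the same signs as $\sigma$ on the $l_z$ and on the finitely many tangent weights involved.

The representations of $Q_a$ on which all cycles of negative weight are nilpotent form a Serre subcategory $\mathcal{S}$. Its unframed series is $\A^\sigma$. The spaces $\mathcal{M}_d^\pm$ are projective over the affine quotient, whose functions are generated by traces of cycles. Hence their attracting loci consist of the representations in $\mathcal{S}$. A nondegenerate critical point has virtual class $1$. By (b) and Lemma \ref{lemfix}, the generating series of these attracting loci are $Z_a^\pm$.

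A representation of dimension $(d,1)$ has a unique cyclic subrepresentation with unframed quotient. It also has a unique unframed subrepresentation with cocyclic quotient. These are its Harder-Narasimhan filtrations for the two stability parameters that vanish on $Q_0$ and equal $\pm1$ at $\infty$.

Write $\Theta^\pm$ for $Z_a^\pm$ with $x^d$ replaced by $x^{(d,1)}$. By (a), both $\nu^{-1}\Theta^+\A^\sigma$ and $\nu^{-1}\A^\sigma\Theta^-$ equal the part of the series of $\mathcal{S}$ with dimension one at $\infty$. The factor $\nu^{-1}$ accounts for scalar automorphisms. In $Q_a$ we have
\[
\langle (d,0),(d',1)\rangle=\langle d,d'\rangle+g_a(d),
\]
so the identity $\Theta^+\A^\sigma=\A^\sigma\Theta^-$ is \eqref{main}.

$ii)$ If $\sigma(l_z)<0$, then $a$ lies on no zig-zag path of $z$. So $i$ and $j$ are in the same strip, and $g_a(\alpha_k^z)=0$. Thus $E^\sigma$ is central and fixed by $S_a$.

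$iii)$ Series in $x^\delta$ are central and fixed by $S_a$, so the given products are solutions. Conversely, write a solution as $U=\A^\sigma V$. By $i)$,
\[
Z_a^-S_a^{-1}(V)=S_a(V)Z_a^-.
\]
Suppose that $V_d\neq0$ for some $d\notin\mathbb{N}\delta$, and take such a $d$ of least total dimension. In degree $d$ the terms $V_{n\delta}$ contribute equally to both sides. There remains $(\LL^{g_a(d)/2}-\LL^{-g_a(d)/2})V_d=0$. Since $d$ is not constant, $g_a(d)\neq0$ for some arrow of the tree, a contradiction. $\Box$

\begin{corollary}\label{correc}
Put $U_0=1$ and choose the $U_{n\delta}$, $n\geq1$, arbitrarily. For $d\notin\mathbb{N}\delta$ choose an arrow $a$ with $g_a(d)\neq0$, and define
\begin{align}\label{rec}
U_d=\sum_{\substack{d'+d''=d\\ d''\neq0}}U_{d'}\,\frac{\LL^{-c/2}Z^+_{a,d''}-\LL^{c/2}Z^-_{a,d''}}{\LL^{g_a(d)/2}-\LL^{-g_a(d)/2}},\qquad c=\langle d',d''\rangle+g_a(d').
\end{align}
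The result does not depend on the chosen arrows. For every generic $\theta$, the factorization \eqref{HN} of $E^\sigma U$ has exponent $\Omega_{\theta,d}$ at each $d\notin\mathbb{N}\delta$.
\end{corollary}

Proof: There is a unique $f$ such that $f(x^\delta)\A^\sigma$ has the chosen coefficients on $\mathbb{N}\delta$. This series satisfies \eqref{rec}, which is the degree $d$ part of \eqref{main}, so it equals $U$. The central factor $f$ only changes the exponents on $\mathbb{N}\delta$. $\Box$

\subsection{The numerical limit}

On series with coefficients in $\mathbb{Z}[\LL^{\pm1/2}]$, the substitution
\[
\LL^{1/2}\mapsto-1,\qquad x^d\mapsto(-1)^{\chi(d,d)}y^d
\]
is a ring homomorphism to $\mathbb{Z}[[y]]$, which we call the numerical limit. The DT transformation $T$ is the substitution induced on $\mathbb{Z}[[y]]$ by $f\mapsto\A f\A^{-1}$. It is well defined and given by the standard formula
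\begin{align}\label{defT}
T(y)_k=y_k\prod_{s(a)=k}F_{t(a)}(y)\prod_{t(a)=k}F_{s(a)}(y)^{-1},
\end{align}
as the next proof recalls.

\begin{theorem}\label{theonum}
For every arrow $a:i\to j$,
\begin{align}\label{funeq}
F_j(y)\,F_a^+(y)=F_i(y)\,F_a^-(T(y)).
\end{align}
Moreover $T=(Y^-)^{-1}\circ Y^+$, with $Y^\pm$ as in \eqref{defY}.
\end{theorem}

Proof: Conjugation by $\A$ and by $\A^\sigma$ agree. Put $G(g)=\A^\sigma S_g^{-2}(\A^\sigma)^{-1}$. For $g(d)=d_i$, this series has numerical limit $F_i$ by (d). We have $G(g+g')=G(g)S_g^{-2}(G(g'))$, and $S_g^{2}$ becomes the identity in the limit. So for $g(d)=\sum_i n_id_i$, the series $G(g)$ has coefficients in $\mathbb{Z}[\LL^{\pm1/2}]$ and limit $\prod_iF_i^{n_i}$. Now $\A x^d\A^{-1}=G(\langle\cdot,d\rangle)x^d$, which gives \eqref{defT}.

Applying $S_a^{-1}$ to \eqref{main} gives
\[
S_a^{-1}(Z_a^+)=\A\,S_a^{-1}(Z_a^-)\,\A^{-1}\,G(g_a).
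\]
By \eqref{parity}, $S_a^{-1}(Z_a^\pm)$ has limit $F_a^\pm$, and \eqref{funeq} follows.

Multiply the identities $F_a^+(y)/F_a^-(T(y))=F_{s(a)}/F_{t(a)}$ over the arrows leaving $k$ and over those entering $k$. There are equally many of each, so the right side becomes $y_k/T(y)_k$. This says that $Y_k^+(y)=Y_k^-(T(y))$. Finally $Y^-$ is invertible, since $Y_k^-=y_k(1+O(y))$. $\Box$

\section{Stokes multipliers of the mirror curve}

In this section the tiling is \emph{geometrically consistent}: in the plane, zig-zag paths are neither closed nor self-intersecting, and two of them share at most one edge.

\subsection{Strands and wedges}

Draw each zig-zag path as a curve through the midpoints of its edges, called a \emph{strand}. We say that the edges and vertices of the zig-zag path lie on the strand. Two strands cross at most once. They cut the plane into \emph{cells}, one for each tile and one for each vertex of $\Gamma$.

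Orient each strand $\ell$ so that its black vertices are on its right. We call this side $1$, the other side $0$, and we write $h_\ell\in\{0,1\}$ for the side of a cell. Two strands are \emph{parallel} if they have the same oriented direction.

Name the two strands through an edge $e$ by $\eta_e$ and $\zeta_e$, so that $s(e)$ and $t(e)$ belong respectively to the wedges
\[
C_e^+=\{\tau: h_{\eta_e}(\tau)=0,\ h_{\zeta_e}(\tau)=1\},\qquad C_e^-=\{\tau:h_{\eta_e}(\tau)=1,\ h_{\zeta_e}(\tau)=0\}.
\]
The wedge $C_e^+$ is bounded by the forward halves of the two strands. At $e$, the strand $\eta_e$ passes to side $1$ of $\zeta_e$. The strand $\zeta_e$ passes to side $0$ of $\eta_e$, running from the black end of $e$ to the white end. Along any strand, the roles $\eta$ and $\zeta$ alternate.

\begin{lemma}\label{lemcell}
Let a cell $c$ be bounded by $\ell_1,\dots,\ell_n$, in cyclic order. For any other cell $c'$, the $k$ such that $\ell_k$ separates $c'$ from $c$ form a nonempty proper cyclic interval.
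\end{lemma}

Proof: For a generic point outside $c$, count the $k$ such that $\ell_k$ separates it from $c$ and $\ell_{k-1}$ does not. Away from $c$, the strand $\ell_k$ consists of two rays. It crosses $\ell_{k-1}$ and $\ell_{k+1}$ only at the corners of $c$, so each ray is separated from $c$ by exactly one of them. In particular the $\ell_k$ are distinct, and the count does not change when the point crosses $\ell_k$. Next to a side of $c$ the count is $1$, so it is $1$ everywhere. $\Box$

\begin{lemma}\label{lemmatch}
$i)$ For a tile $u$, the set $m_u=\{e:u\in C_e^-\}$ is a perfect matching of $\Gamma$. The excess of a path starting at $u$ is the number of its arrows in $m_u$. Every tile has an outgoing arrow outside $m_u$.

$ii)$ For an arrow $a:u\to v$ we have $\Delta_a^\pm=C_a^\pm$, and for every arrow $e$,
\begin{align}\label{height}
1_{m_u}(e)-1_{m_v}(e)=1_{C_a^+}(t(e))-1_{C_a^+}(s(e)).
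\end{align}
\end{lemma}

Proof: $i)$ The arrows around a vertex of $\Gamma$ go from the tile beyond $\ell_{k-1}$ to the tile beyond $\ell_k$, where the $\ell_k$ bound the cell of the vertex. Such an arrow is in $m_u$ if and only if $\ell_k$ separates $u$ from the vertex and $\ell_{k-1}$ does not. By Lemma \ref{lemcell} this happens exactly once.

Now apply the lemma to a tile $\tau$. Each bounding strand passes through one incoming and one outgoing arrow of $\tau$. An outgoing arrow is in $m_u$ only if both its strands separate $u$ from $\tau$, so some outgoing arrow is outside $m_u$. An incoming arrow is in $m_u$ if and only if neither of its strands separates, so for $\tau\neq u$ some incoming arrow is outside $m_u$.

The number of arrows of a path in $m_u$ is invariant under the relations, and equals $1$ for $\kappa$. Hence no nontrivial closed path avoids $m_u$. Going backwards along an arrow outside $m_u$ does not increase the number of strands separating the current tile from $u$, so it keeps us in a finite set of tiles. Starting from any $\tau$, we must therefore reach $u$. The resulting path avoids $m_u$, so it is minimal, and the formula for the excess follows.

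$ii)$ By the same argument with arrows reversed, the excess of a path ending at $\tau$ is the number of its arrows $e$ with $\tau\in C_e^+$. So for a path $\rho:v\to\tau$, the excess of $\rho a$ is that of $\rho$ plus $1_{C_a^+}(\tau)$. This gives $\Delta_a^+=C_a^+$, and dually $\Delta_a^-=C_a^-$. Comparing this identity for $\rho$ and $e\rho$, and using $i)$, gives \eqref{height}. $\Box$

\subsection{The mirror operator and its formal solutions}

We work over the completion of $\mathbb{Q}(y)$ for the order of vanishing at $y=0$, and all limits refer to this valuation. Choose nonzero edge weights $\K_e$ such that, for each tile $\tau$ of colour $k$ with $2n$ edges,
\begin{align}\label{kast}
\prod_{s(e)=\tau}\K_e\prod_{t(e)=\tau}\K_e^{-1}=(-1)^{n-1}y_k.
\end{align}
Such weights exist, and are unique up to gauge transformations at the vertices. The \emph{mirror operator} $\K(y)$ sends a function $\psi$ on black vertices to the function
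\[
w\mapsto\sum_{e=wb}\K_e\psi(b)
\]
on white vertices.

When $y^\delta=1$ the weights can be taken doubly periodic, and the determinant of the Fourier transform defines the mirror curve. In general they can be taken periodic in any one direction. The translations of $L$ then commute with $\K(y)$ after a gauge transformation, and generate a quantum torus with parameter $q=y^\delta$.

Let $\ell$ be a strand and $l\in L$ its primitive forward period. Number the parallel strands $\ell=\ell_0,\ell_1,\dots$ towards side $1$. The vertices between $\ell_n$ and $\ell_{n+1}$ that lie on neither strand are called the \emph{inner vertices} of this strip.

\begin{lemma}\label{lemformal}
$i)$ Modulo $l$, the inner vertices of a strip have exactly one perfect matching.

$ii)$ In an $l$-periodic gauge, there is a solution $\psi_\ell$ of $\K(y)\psi=0$ which is an eigenvector of the translation $l$, vanishes on side $0$ of $\ell$, and does not vanish on $\ell$. It is unique up to a scalar.

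$iii)$ For $n\geq1$, the ratio $\psi_\ell/\psi_{\ell_n}$ tends to $0$ along the forward end of $\ell_n$.
\end{lemma}

Proof: $i)$ The two corner matchings at the ends of the corresponding side $z$ agree on the inner vertices and match them among themselves. Suppose there were another matching of these vertices, and insert it in both corner matchings. This translates both corners by the same vector parallel to $z$. Both points must stay in the toric diagram, so the vector is zero. This contradicts the uniqueness of corner matchings.

$ii)$ Consider eigenvectors of $l$ with eigenvalue $\lambda$. Order the vertices modulo $l$ in blocks: those on $\ell_0$, the inner vertices of the first strip, those on $\ell_1$, and so on. Every edge crossing a strand lies on it, with its black end on side $1$. So the equations of a block involve only that block and earlier ones.

By $i)$, the determinant of an inner block is a single product of weights, so it is nonzero. The block of $\ell_n$ is a cyclic system of two-term equations. It is singular only for
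\[
\lambda=\lambda_n=\pm\prod_{\zeta_e=\ell_n}\K_e\prod_{\eta_e=\ell_n}\K_e^{-1},
\]
the products being over one period. By \eqref{kast}, $\lambda_0/\lambda_n=\pm y^{d}$, where $d\neq0$ counts the tiles between $\ell_0$ and $\ell_n$ modulo $l$. The first block forces $\lambda=\lambda_0$ and has a one-dimensional kernel, and all later blocks are then invertible.

$iii)$ The ratio is multiplied by $\lambda_0/\lambda_n$ at each period. $\Box$

\medskip
We call $\psi_\ell$ the \emph{formal solution} of $\ell$. The definition is compatible with changes of $l$-periodic gauge, so it makes sense in any gauge.

\subsection{Crystals as paths}

Fix an arrow $a:u\to v$, with black end $b_a$. Write $C=C_a^+$, $\eta=\eta_a$, $\zeta=\zeta_a$ and $m=m_v$. Let $\bar C$ be the subgraph of $\Gamma$ formed by the edges bordering a tile of $C$. An edge $wb$ is in $\bar C$ if and only if $h_\eta(w)=0$ and $h_\zeta(b)=1$.

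Direct the edges of $m$ from black to white, with weight $-\K_e^{-1}$. Direct the other edges from white to black, with weight $\K_e$. The weight $\wt$ of a directed path is the product of the weights of its edges.

\begin{lemma}\label{lempath}
$i)$ The graph $\bar C$ contains the edge of $m$ at each of its vertices, and has no directed cycle.

$ii)$ The boundary $\gamma_\emptyset$ of $C$ is a directed path, which comes from infinity along $\eta$ and leaves along $\zeta$. Sending $\pi$ to the boundary $\gamma_\pi$ of $C\setminus\pi$ is a bijection from $\Pi_a^+$ to the directed paths in $\bar C$ that differ from $\gamma_\emptyset$ in finitely many edges. Every vertex of $\bar C$ lies on some $\gamma_\pi$.

$iii)$ After cancelling common edges, $\wt(\gamma_\pi)/\wt(\gamma_\emptyset)=y^{d_\pi}$.
\end{lemma}

Proof: By \eqref{height}, the arrows leaving $C$ are in $m$, those entering $C$ are in $m_u$, and $m=m_u$ on arrows inside $C$. So a finite subset $\pi\subset C$ is a crystal if and only if all arrows leaving $D=C\setminus\pi$ are in $m$.

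Around a vertex, as many arrows enter $D$ as leave it. So for a crystal, the boundary of $D$ either misses the vertex, or contains its edge of $m$ and exactly one other edge. It is thus a disjoint union of directed paths and cycles. For $D=C$ this gives the first assertions of $i)$ and $ii)$.

A tile outside $C$ is reached from $v$ by a path avoiding $m$. This path stays outside $C$, since it could not leave $C$. So the infinitely many tiles outside $C$ are connected to each other without crossing $\bar C$.

A directed cycle in $\bar C$ would therefore enclose a finite set of tiles not containing $v$. Along the cycle, arrows alternately enter and leave this set. Hence either all entering arrows or all leaving arrows are in $m$. The first case is impossible because every tile is reached from $v$ avoiding $m$. The second is impossible because every tile has an outgoing arrow outside $m$, and no closed path avoids $m$. This proves $i)$, and shows that each $\gamma_\pi$ is a single path.

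Conversely, a directed path as in $ii)$ divides the tiles into two sets. One of them contains all tiles outside $C$, and the other is $D=C\setminus\pi$ with $\pi$ finite. Along the path, arrows alternately leave $D$ and alternately belong to $m$. These two properties agree far away, hence everywhere, so $\pi$ is a crystal. A vertex of $\bar C$ that is not on $\gamma_\emptyset$ is reached by the boundary when the first of its adjacent tiles is added to $\pi$. This proves $ii)$.

For $iii)$, add to $\pi$ one tile $\tau$, of colour $k$ with $2n$ edges. An arc of the boundary of $\tau$ is replaced by the complementary arc. There is only one arc, as otherwise the new boundary would contain a cycle. The weight is multiplied by the left side of \eqref{kast}, with a sign $-1$ for each edge of $m$ around $\tau$.

At each of the two ends of the arc, the edge of $m$ belongs to both paths, so it does not border $\tau$. The other $2n-2$ vertices of $\tau$ are matched along its boundary. The sign is thus $(-1)^{n-1}$, and the weight is multiplied by $y_k$. $\Box$

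\subsection{Subdominant solutions}

A \emph{solution in the wedge} is a function $\Psi$ on the black vertices of $\bar C$ such that
\[
\sum_{e=wb\in\bar C}\K_e\Psi(b)=0
\]
at each white vertex $w$ of $\bar C$. The restriction of $\psi_\zeta$ is one. By Lemma \ref{lempath} $i)$, these equations are equivalent to
\begin{align}\label{step}
\Psi(b)=\sum_{b\to w\to b'}\wt(b\to w\to b')\,\Psi(b'),
\end{align}
where the sum is over directed paths of length two in $\bar C$.

Let $\B$ consist of $\zeta$ and of the strands that have $v$ on side $0$ and whose forward end lies inside the wedge. Write $\ell<\ell'$ if $\ell'$ ends on side $1$ of $\ell$. This is the order of the ends from $\zeta$ towards $\eta$. It is a well-order, because $\B$ is a finite union of sequences of parallel strands receding from $v$. The strands parallel to $\zeta$ form an initial segment of $\B$, and no strand of $\B$ is parallel to $\eta$.

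For a black vertex $b$ of $\bar C$, let $\ell(b)$ be the largest $\ell\in\B$ with $h_\ell(b)=1$. It exists because $\zeta$ qualifies and only finitely many strands separate $b$ from $v$.

\begin{lemma}\label{lemmono}
If $b\to w\to b'$ is a directed path in $\bar C$, then $\ell(b')\leq\ell(b)$.
\end{lemma}

Proof: Recall that where a strand passes to side $1$ of another, the second passes to side $0$ of the first. We make two observations.

First, a strand $\ell\in\B\setminus\{\zeta\}$ has the whole forward half of $\zeta$ on its side $0$. Indeed $a$ is on side $0$, like $v$. If $\zeta$ later passed to side $1$ of $\ell$, then $\ell$ would end on side $0$ of $\zeta$, outside the wedge.

Second, let $f\notin m$ be an edge of $\bar C$ with $\zeta_f\in\B\setminus\{\zeta\}$. We claim that $\eta_f\in\B$ and $\eta_f>\zeta_f$. Since $v\notin C_f^-$ and $h_{\zeta_f}(v)=0$, we have $h_{\eta_f}(v)=0$. After $f$, the strand $\eta_f$ is on side $1$ of $\zeta_f$, so it cannot leave the wedge across $\zeta$. If it left across $\eta$, then $\eta$ would pass from side $1$ to side $0$ of $\eta_f$ after $a$. Then $a$, and so $v$, would be on side $1$ of $\eta_f$, which is false. This proves the claim.

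Now let $\ell\in\B$ satisfy $h_\ell(b')=1$ and $h_\ell(b)=0$. Then $\ell\neq\zeta$, the edge $wb'$ lies on $\ell$, and the edge $bw$ does not. The vertex $w$ is not on $\zeta$: otherwise all edges of $\bar C$ at $w$ would lie on $\zeta$, contradicting the first observation. So all edges at $w$ belong to $\bar C$.

Let $f$ be the edge at $w$ with $\zeta_f=\ell$. It is not $bw$, so it is not in $m$. By the claim, $\eta_f$ is a larger element of $\B$ on which $w$ lies. Repeating this around $w$, we reach an element of $\B$ larger than $\ell$ that passes through the edge $bw$. It has $b$ on side $1$, so $\ell(b)>\ell$. $\Box$

\begin{lemma}\label{lemlead}
$i)$ Sufficiently far along its forward end, each $\ell\in\B$ is a directed path.

$ii)$ Let $\Psi\neq0$ be a solution in the wedge, and let $\ell$ be the least value of $\ell(b)$ on its support. Then $\Psi/\psi_\ell$ is eventually a nonzero constant along the forward end of $\ell$.
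\end{lemma}

Proof: $i)$ Let $l$ be the period of $\ell$, and $f$ an edge with $\zeta_f=\ell$. The backward end of $\ell$ is on side $1$ of $\eta_f$. So $v$ is on side $1$ of $\eta_f+nl$ for large $n$, and then $f+nl\in m$. This proves $i)$.

More generally, for any strand $\xi$ the value $h_{\xi+nl}(v)$ is eventually constant. So within a bounded distance of $\ell$, the matching $m$ is eventually $l$-periodic.

$ii)$ Start at a vertex $b$ with $\Psi(b)\neq0$ and $\ell(b)=\ell$. By \eqref{step} there is an infinite directed path from $b$ along which $\Psi\neq0$. By Lemma \ref{lemmono} and minimality, $\ell(\cdot)=\ell$ along this path. So its black vertices lie between $\ell$ and the next parallel strand $\ell'$, which is also in $\B$.

The path is self-avoiding and stays in the wedge, so it goes to the forward end of this strip. There $m$ is periodic, and by $i)$ it matches the inner vertices among themselves. The path cannot remain among the inner vertices. If it did, it would give an alternating cycle modulo $l$, and so a second matching, contradicting Lemma \ref{lemformal} $i)$.

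The path therefore meets $\ell$ arbitrarily far out. For a black vertex far along $\ell$, every successor in \eqref{step} other than the next black vertex of $\ell$ is on side $0$ of $\ell$. By Lemma \ref{lemmono} it has $\ell(\cdot)<\ell$, so $\Psi$ vanishes there. Thus far along $\ell$, the function $\Psi$ satisfies the same two-term recursion as $\psi_\ell$, and it is not zero. $\Box$

\begin{proposition}\label{propstokes}
There is a unique solution $\Psi_a$ in the wedge that equals $\psi_\zeta$ on $\zeta$ and is \emph{subdominant}, meaning that $\Psi_a/\psi_\ell\to0$ along the forward end of every $\ell\in\B\setminus\{\zeta\}$. It agrees with $\psi_\zeta$ at every vertex $b$ such that $\ell(b)$ is parallel to $\zeta$. Along the forward end of $\eta$, the following limit exists:
\begin{align}\label{stokes}
\mu_a^+:=\lim\frac{\Psi_a}{\psi_\eta}=\frac{\psi_\zeta(b_a)}{\psi_\eta(b_a)}\;F_a^+(y).
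\end{align}
\end{proposition}

Proof: Uniqueness follows from Lemma \ref{lemlead} $ii)$ applied to the difference of two solutions.

A directed path in $\bar C$ that reaches $\zeta$ follows it from then on. Define $\Psi_a(b)=\sum\wt(\gamma)\psi_\zeta(b')$, summed over the directed paths $\gamma$ from $b$ stopped at their first black vertex $b'$ on $\zeta$. To see that this converges, choose a path $\gamma_\pi$ through $b$, and put its part before $b$ in front of each $\gamma$. By Lemma \ref{lempath}, the terms are then a fixed constant times the monomials of distinct crystals. The sum satisfies \eqref{step} and equals $\psi_\zeta$ on $\zeta$.

Let $b_0,b_1,\dots$ be consecutive black vertices far along $\ell\in\B\setminus\{\zeta\}$. By the two-term recursion for $\psi_\ell$, the quantity $\Psi_a(b_n)\psi_\ell(b_0)/\psi_\ell(b_n)$ is the part of the sum $\Psi_a(b_0)$ over paths that follow $\ell$ up to $b_n$. Each path occurs for only finitely many $n$, so this part tends to $0$. Hence $\Psi_a$ is subdominant.

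Similarly, let $b$ be a black vertex on the forward half of $\eta$. By Lemma \ref{lempath},
\[
\frac{\Psi_a(b)}{\psi_\eta(b)}=\frac{\psi_\zeta(b_a)}{\psi_\eta(b_a)}\sum_\pi y^{d_\pi},
\]
where the sum is over the crystals such that $\gamma_\pi$ agrees with $\gamma_\emptyset$ before $b$. Letting $b$ go to infinity gives \eqref{stokes}.

Finally, by Lemma \ref{lemformal} $iii)$, the ratio $(\Psi_a-\psi_\zeta)/\psi_\ell$ tends to $0$ for every $\ell\in\B$ parallel to $\zeta$. These strands form an initial segment of $\B$, so the remaining assertion follows from Lemma \ref{lemlead} $ii)$. $\Box$

\medskip
We call $\mu_a^+$ the \emph{Stokes multiplier} of $\K(y)$ at $a$. For a corner arrow, all strands of $\B$ are parallel to $\zeta$. Then $\Psi_a=\psi_\zeta$, and the D4-brane series of \cite{NYY} is the connection coefficient $\lim\psi_\zeta/\psi_\eta$ between two formal solutions normalized at $b_a$.

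\subsection{The DT transformation}

Reflecting the plane reverses the arrows and the orientations of the strands, and exchanges $C_a^+$ with $C_a^-$. By \eqref{kast}, it identifies $\K(1/y)$ with the mirror operator of the reflected tiling at $y$. So $\K(1/y)$ has Stokes multipliers $\mu_a^-$, defined in the wedges $C_a^-$. They are given by \eqref{stokes} with $\eta$ and $\zeta$ exchanged and $F_a^+$ replaced by $F_a^-$.

\begin{theorem}\label{theoRH}
Let $y'_k=y_k(1+O(y))$ be formal power series. The following are equivalent:

$i)$ $y'=T(y)$.

$ii)$ The formal solutions can be normalized so that, for every edge $a$ of $\Gamma$,
\[
\mu_a^+\big(\K(y)\big)=\mu_a^-\big(\K(1/y')\big).
\]
\end{theorem}

Proof: Rescaling each $\psi_\ell$ by $c_\ell$ multiplies $\mu_a^+$ by $c_{\zeta_a}/c_{\eta_a}$. We claim that a family $(r_a)$ is of this form if and only if its product over the corners of every cell is $1$.

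The condition is necessary, because each side of a cell has the role $\eta$ at one of its ends and $\zeta$ at the other. For the converse, cut the strands into segments at the crossings. Join cyclically the four segments at each crossing $a$, and put $r_a$ on each join from $\eta_a$ to $\zeta_a$. This is a cochain on a planar graph whose faces are the crossings and the cells. It is closed by hypothesis, so it is the coboundary of a function $c$ on segments. Opposite segments at a crossing have the same value, so $c$ is constant along strands. This proves the claim.

So $ii)$ holds if and only if $\mu^+$ and $\mu^-$ have the same product around every cell. We compute these products from \eqref{stokes}. A side of a cell joins two edges $e,e'$ of a strand $\ell$, with $\zeta_e=\eta_{e'}=\ell$. It contributes $\psi_\ell(b_e)/\psi_\ell(b_{e'})$. This equals $1$ if the two edges meet at a black vertex, and $-\K_{e'}/\K_e$ if they meet at a white vertex. For the cell of a tile, in the second case $e$ is outgoing and $e'$ is incoming. Using \eqref{kast}, we find
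\[
\prod_a\mu_a^+=
\begin{cases}
\prod_aF_a^+(y)&\text{around a black vertex,}\\
(-1)^n\prod_aF_a^+(y)&\text{around a white vertex of valency }n,\\
-1/Y_k^+(y)&\text{around a tile of colour }k.
\end{cases}
\]
The same formulas hold for $\mu^-(\K(1/y'))$, with $F_a^-(y')$ and $Y_k^-(y')$.

If $ii)$ holds, then $Y^+(y)=Y^-(y')$, and $y'=T(y)$ by Theorem \ref{theonum}. Conversely, if $y'=T(y)$, the products around tiles agree by the same theorem. The arrows around a vertex form a cycle, so the factors $F_i/F_j$ in \eqref{funeq} cancel. Hence the products around vertices agree too. $\Box$

\section{Examples of toric quivers}

\subsection{A local curve}

$\bullet$ The conifold

\medskip
Here $T$ is the identity. Put $q=y_0y_1$ and take an arrow $a:0\to1$. A crystal in $\Pi_a^+$ is a pair of partitions, one for each colour, the second obtained from the first by removing some corners. Hence
\[
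F_a^+=\prod_{n\geq1}\frac{1+y_0q^{n-1}}{1-q^n},\qquad F_a^-=\prod_{n\geq1}\frac{1+y_1q^{n-1}}{1-q^n}.
\]
Equation \eqref{funeq} says that $F_0/F_1=F_a^+/F_a^-$. This agrees with the formula of Szendr\H{o}i and Young \cite{Sze,You},
\[
F_0=\prod_{n\geq1}\frac{(1+y_0q^{n-1})^n(1+y_1q^n)^n}{(1-q^n)^{2n}}.
\]

\subsection{A threefold with a compact divisor}

$\bullet$ $\mathbb{C}^3/\mathbb{Z}_3$, or local $\mathbb{P}^2$

\medskip
There are three arrows $k\to k+1$ for each $k\in\mathbb{Z}/3\mathbb{Z}$. The series $F_k$ counts plane partitions in which the box $(n_1,n_2,n_3)$ has colour $k+n_1+n_2+n_3$. The crystals are ordinary partitions. Put
\[
P(y_0,y_1,y_2)=\sum_\lambda\prod_{(n_1,n_2)\in\lambda}y_{n_1+n_2}=1+y_0+2y_0y_1+y_0y_1^2+2y_0y_1y_2+\cdots
\]
For $a:0\to1$ we have $F_a^+=P(y_0,y_1,y_2)$ and $F_a^-=P(y_1,y_0,y_2)$. Equation \eqref{funeq} becomes
\begin{align}\label{P2}
F_1\;P(y_0,y_1,y_2)=F_0\;P\Big(y_1\frac{F_2^3}{F_0^3},\ y_0\frac{F_1^3}{F_2^3},\ y_2\frac{F_0^3}{F_1^3}\Big).
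\end{align}
As a check, at $y_2=0$ both sides equal $1+y_1+y_0(1+y_1)^3$, and on both sides the coefficient of $y_0y_1y_2$ is $8$.

Write $P_k=P(y_k,y_{k+1},y_{k+2})$, so that $Y_k^+=y_k/(P_{k-1}P_k)^3$. If $\iota$ exchanges $y_1$ and $y_2$, then $Y^-=\iota\circ Y^+\circ\iota$. So the DT transformation of local $\mathbb{P}^2$ is the commutator
\[
T=\iota\circ(Y^+)^{-1}\circ\iota\circ Y^+.
\]

We end with a check of the cohomological equation. Choose $\sigma$ as in Theorem \ref{theoref} $ii)$, and keep the dimension vectors $d\leq(2,1,1)$. With $[2]=\LL^{1/2}+\LL^{-1/2}$ and $[3]=\LL+1+\LL^{-1}$,
\begin{align*}
Z_a^+&=1+x^{100}+[2]x^{110}+(\LL+1)x^{111}+(\LL+1)x^{211}+\cdots\\
Z_a^-&=1+x^{010}+[2]x^{110}+x^{210}+(\LL+1)x^{111}+[3]x^{211}+\cdots
\end{align*}
Starting from $\A_{111}=(\LL^4+\LL^3-\LL)/(\LL-1)^3$ and the coefficients supported on at most two nodes, the recursion \eqref{rec} gives
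\[
\A_{211}=\frac{\LL^{5/2}(\LL^4+\LL^3-1)}{(\LL-1)^4(\LL+1)}.
\]
Dimensional reduction along the arrows $2\to0$ gives the same value. The reduced variety consists of three vectors of $\mathbb{C}^3$, two of which have zero exterior product with the third, and its class is $\LL^6+\LL^2(\LL^3-1)$.

\begin{thebibliography}{99}
\bibitem{Bir} G. D. Birkhoff, The generalized Riemann problem for linear differential equations and the allied problems for linear difference and $q$-difference equations, Proc. Amer. Acad. Arts Sci. 49 (1913).
\bibitem{BDLP} P. Bousseau, P. Descombes, B. Le Floch, B. Pioline, BPS dendroscopy on local $\mathbb{P}^2$, Comm. Math. Phys. 405 (2024).
\bibitem{Bro} N. Broomhead, Dimer models and Calabi-Yau algebras, Mem. Amer. Math. Soc. 215 (2012), arXiv:0901.4662.
\bibitem{CKP} \.I. \c{C}anak\c{c}\i, A. King, M. Pressland, Perfect matching modules, dimer partition functions and cluster characters, Adv. Math. 443 (2024).
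\bibitem{CN} C. C\'ordova, A. Neitzke, Line defects, tropicalization, and multi-centered quiver quantum mechanics, JHEP (2014).
\bibitem{DM} B. Davison, S. Meinhardt, Cohomological Donaldson-Thomas theory of a quiver with potential and quantum enveloping algebras, Invent. Math. 221 (2020), arXiv:1601.02479.
\bibitem{DL} F. Del Monte, P. Longhi, The threefold way to quantum periods: WKB, TBA equations and $q$-Painlev\'e, SciPost Phys. 15 (2023).
\bibitem{Des} P. Descombes, Cohomological DT invariants from localization, J. Lond. Math. Soc. 106 (2022), 2959--3007.
\bibitem{GMN1} D. Gaiotto, G. Moore, A. Neitzke, Wall-crossing, Hitchin systems, and the WKB approximation, Adv. Math. 234 (2013).
\bibitem{GMN2} D. Gaiotto, G. Moore, A. Neitzke, Framed BPS states, Adv. Theor. Math. Phys. 17 (2013).
\bibitem{GK} A. Goncharov, R. Kenyon, Dimers and cluster integrable systems, arXiv:1107.5588.
\bibitem{GS} A. Goncharov, L. Shen, Donaldson-Thomas transformations of moduli spaces of $G$-local systems, Adv. Math. 327 (2018), arXiv:1602.06479.
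\bibitem{KS} M. Kontsevich, Y. Soibelman, Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson-Thomas invariants, arXiv:1006.2706.
\bibitem{Lon} P. Longhi, Instanton particles and monopole walls in 5D SU(2) supersymmetric Yang-Mills theory, Phys. Rev. Lett. 126 (2021).
\bibitem{MR} S. Mozgovoy, M. Reineke, On the noncommutative Donaldson-Thomas invariants arising from brane tilings, Adv. Math. 223 (2010), arXiv:0809.0117.
\bibitem{MS} G. Muller, D. Speyer, The twist for positroid varieties, Proc. Lond. Math. Soc. 115 (2017).
\bibitem{NYY} T. Nishinaka, S. Yamaguchi, Y. Yoshida, Two-dimensional crystal melting and D4-D2-D0 on toric Calabi-Yau singularities, arXiv:1304.6724.
\bibitem{Pos} A. Postnikov, Total positivity, Grassmannians, and networks, arXiv:math/0609764.
\bibitem{RSZ} J.-P. Ramis, J. Sauloy, C. Zhang, Local analytic classification of $q$-difference equations, Ast\'erisque 355 (2013).
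\bibitem{Sem} M. Semenyakin, Topological string amplitudes and Seiberg-Witten prepotentials from the counting of dimers in transverse flux, JHEP (2022).
\bibitem{Sze} B. Szendr\H{o}i, Non-commutative Donaldson-Thomas invariants and the conifold, Geom. Topol. 12 (2008).
\bibitem{Weng} D. Weng, Donaldson-Thomas transformation of Grassmannian, arXiv:1603.00972; Donaldson-Thomas transformation of double Bruhat cells in semisimple Lie groups, arXiv:1611.04186.
\bibitem{Xing} Y. Xing, Refined attractor Donaldson-Thomas invariants of quiver models for local toric del Pezzo surfaces and local $\mathrm{PdP}_2$, arXiv:2612.05298.
\bibitem{You} B. Young, Computing a pyramid partition generating function with dimer shuffling, J. Combin. Theory Ser. A 116 (2009).
\end{thebibliography}

\end{document}
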